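\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[1]

\def\g{\mathfrak g}\def\h{\mathfrak h}\def\m{\mathfrak m}
\def\s{\mathfrak s}\def\q{\mathfrak q}\def\p{\mathfrak p}
\def\z{\mathfrak z}\def\fa{\mathfrak a}\def\fk{\mathfrak k}
\def\fl{\mathfrak l}\def\fu{\mathfrak u}\def\fv{\mathfrak v}
\def\fr{\mathfrak r}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Prob{\mathbb P}
\def\G{\mathrm G}\def\K{\mathrm K}\def\M{\mathrm M}
\def\Hg{\mathrm H}\def\Lg{\mathrm L}\def\Pg{\mathrm P}\def\Sg{\mathrm S}
\def\X{\mathsf X}\def\Y{\mathsf Y}\def\V{\mathsf V}
\def\T{\mathsf T}\def\N{\mathsf N}
\def\U{\mathcal U}\def\Mm{\mathcal M}\def\Hh{\mathcal H}\def\D{\mathcal D}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title[Singular automorphic forms]
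{Quantum unique ergodicity\\ for singular automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quantum unique ergodicity for the Maass forms attached to degenerate
principal series with a large regular parameter, on every compact irreducible
locally symmetric space, and for the harmonic one-forms of large weight on
every compact complex hyperbolic manifold of dimension at least two. No Hecke
operators are used. Both results follow from an uncertainty principle for
automorphic forms attached to singular semisimple coadjoint orbits.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction.}

Howe's theory of rank \cite{Ho} singles out the small unitary representations
of a classical group $\G$. Li \cite{Li} identified them with the
representations that occur in Howe's correspondence in the stable range, and
Przebinda \cite{Pr} described their characters and wave front sets. They are
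attached to the coadjoint orbits in the image of a moment map, and the points
of that image have large centralizers. When such representations occur in
$L^2(\Gamma\backslash\G)$ they are a source of exceptional behavior: they are
not tempered, and they give eigenfunctions with abnormally large values, see
\cite{BM}. We shall see that the large centralizers also force the mass of
these functions to spread evenly.

The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} says
that the measures $|\varphi|^2\,d\vol$ become uniform as $\varphi$ runs through
the normalized eigenfunctions of a compact negatively curved manifold. The same
question is asked for the joint eigenfunctions on a locally symmetric space of
higher rank. The positive answers of Lindenstrauss \cite{Lin} and of Silberman
and Venkatesh \cite{SV,SV2} concern Hecke eigenfunctions. So do the results of
Marshall \cite{Ma} on cohomological forms, of J\"a\"asaari, Lester and Saha
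\cite{JLS} on Saito--Kurokawa lifts (under the generalized Riemann hypothesis),
and of Shem-Tov, Silberman and de Faveri \cite{SS,FS} on hyperbolic
$4$-manifolds. Without Hecke operators one knows, for example, that the limits
have a uniform component on certain spaces of higher rank \cite{AS}, and full
support on hyperbolic surfaces \cite{DJ}.

Throughout, $\G$ is a connected semisimple Lie group with finite center and no
compact factors, $\K\subseteq\G$ is a maximal compact subgroup,
$\Gamma\subseteq\G$ is an irreducible lattice, $\X=\Gamma\backslash\G$ and
$\Y=\X/\K$. The invariant probability measures are denoted by $dx$ and
$\vol_\Y$. Limits of measures are tested against continuous compactly supported
functions.

A Maass form is a joint eigenfunction in $L^2(\Y)$ of the invariant
differential operators. It has a parameter in $\fa_\C^*$, defined up to the
Weyl group and equal to $\rho$ for the constants. Let $\Pg$ be a standard
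parabolic subgroup with Levi factor $\Lg$ and split center
$\fa_\Pg\subseteq\fa$. Let $\rho_\Lg$ be the half sum of the positive
restricted roots of $\Lg$, counted with multiplicities.

\begin{thm}\label{maass}
Suppose $\Pg\ne\G$ is not minimal. Let $\varphi_n$ be Maass forms of norm one
with parameters $\rho_\Lg+i\lambda_n$, where $\lambda_n\in\fa_\Pg^*$ and
$|\lambda_n|\to\infty$. Assume that
\begin{equation}\label{regular}
\liminf_n\ |\langle\lambda_n,\alpha\rangle|/|\lambda_n|>0
\qquad\text{for every restricted root $\alpha$ outside $\Lg$.}
\end{equation}
Then every limit of the measures $|\varphi_n|^2\vol_\Y$ is a multiple of
$\vol_\Y$. In particular, if $\Y$ is compact, then
$|\varphi_n|^2\vol_\Y\to\vol_\Y$.
\end{thm}

Condition \eqref{regular} is automatic if $\Pg$ is maximal. For the dual pair
$(\mathrm O_{p,q},\mathrm{Sp}_{2r}(\R))$ in the stable range, the spherical
lifts of the unitary principal series have parameters of this form, with $\Lg$
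of type $\mathrm{GL}_1(\R)^r\times\mathrm O_{p-r,q-r}$. We check in section
\ref{equality} that a fixed compact $\Y$ may carry infinitely many such forms.

Our second theorem concerns negative curvature, and includes the
non-arithmetic lattices. A finite dimensional representation of $\G$ defines a
flat bundle on $\Y$, which we equip with its usual admissible metric,
\cite[chapters II and VII]{BW}.

\begin{thm}\label{harmonic}
Let $\Gamma$ be cocompact and torsion free. Let $\omega_k$ be harmonic $j$-forms
of norm one on $\Y$ with coefficients in $E_k$, where $k$ runs through a
sequence tending to infinity.
\begin{itemize}
\item[(a)] Suppose $\G=\mathrm{SU}_{d,1}$, $d\geq2$, $j=1$, and $E_k$ is the
$k$-th symmetric power of $\C^{d+1}$ or of its dual. Then
$|\omega_k|^2\vol_\Y\to\vol_\Y$.
\item[(b)] Suppose $\G=\mathrm{SO}^0_{d,1}$, $1\leq j\leq(d-2)/2$, and $E_k$
has highest weight $k(\mu_1,\dots,\mu_j,0,\dots,0)$ with fixed integers
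$\mu_1\geq\dots\geq\mu_j>0$. Then every limit of $|\omega_k|^2\vol_\Y$ is a
countable convex combination of $\vol_\Y$ and the normalized volumes of closed
immersed totally geodesic submanifolds of codimension at most $j$.
\item[(c)] In (b), with $j=\mu_1=1$, the normalized volume of any connected
closed immersed totally geodesic hypersurface is such a limit.
\end{itemize}
\end{thm}

If $j=1$ and $\Gamma$ is not arithmetic, the combination in (b) is finite, by
\cite{BFMS}.

Both theorems come from one statement about coadjoint orbits. We identify
$\g_\C^*$ with $\g_\C$ via the Killing form $B$ and write
$\zeta(Y)=B(\zeta,Y)$. Let $\G_\C$ be the adjoint group of $\g_\C$, $\U$ its
enveloping algebra and $R$ the right regular representation on $L^2(\X)$. Fix a
semisimple element $\xi\in\g$. Let $\fl$ be its centralizer in $\g_\C$, $\z$ the
center of $\fl$ and $\q=\fl+\fu$ a parabolic subalgebra. Each $\chi\in\z$ is a
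character of $\q$ and defines a generalized Verma module
$\Mm(\chi)=\U\otimes_{\U(\q)}\C_\chi$.

A sequence of smooth unit vectors $\varphi_n\in L^2(\X)$ is \emph{attached to
$\xi$} if there are positive numbers $h_n\to0$, elements $\xi_n\to\xi$ of
$\z\cap\g$ and elements $\chi_n=i\xi_n/h_n+O(1)$ of $\z$ such that
\begin{gather}
R(I_n)\varphi_n=0,\quad
\text{where $I_n\subseteq\U$ is the annihilator of $\Mm(\chi_n)$,}\label{ann}\\
\|R(Y_1)\cdots R(Y_k)\varphi_n\|=O(h_n^{-k})
\qquad(k\geq1,\ Y_1,\dots,Y_k\in\g).\label{freq}
\end{gather}

For a semisimple $\zeta\in\g$ let $\M_\zeta$ be the identity component of its
centralizer in $\G$ and let $\Sg_\zeta$ be the product of the noncompact simple
factors of $\M_\zeta$. The space $\fv_\zeta=[\zeta,\g]=\m_\zeta^\perp$ carries
two symplectic forms, dual to each other,
\[
\sigma(Y,Y')=\zeta([Y,Y']),\qquad
\sigma^*(Y,Y')=B(Y,(\ad\zeta)^{-1}Y').
\]
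If $\h$ is a subalgebra containing $\s_\zeta$, then
$[\s_\zeta,\h^\perp]\subseteq\fv_\zeta$, because
$[\s_\zeta,\m_\zeta]\subseteq\h$.

\begin{thm}\label{main}
Let $\varphi_n$ be attached to $\xi$. Every limit of $|\varphi_n|^2dx$ has the
form $\int\nu\,d\Prob(\zeta,\nu)$, where $\Prob$ is a probability measure on
the pairs consisting of a point $\zeta\in\g\cap\G_\C\xi$ and a measure $\nu$ on
$\X$ of mass at most one, and almost every pair has the following properties.
\begin{itemize}
\item[(a)] The measure $\nu$ is $\M_\zeta$-invariant.
\item[(b)] For $\nu$-almost all $x$, the $\Sg_\zeta$-ergodic component of $\nu$
at $x$ is the invariant measure on a closed orbit $x\Hg_x$ of a connected group
$\Hg_x\supseteq\Sg_\zeta$, and $[\s_\zeta,\h_x^\perp]$ is isotropic for
$\sigma^*$.
\item[(c)] If $\ad\xi$ has real eigenvalues and $\Sg_\xi\ne\{1\}$, then $\nu$
is a multiple of $dx$.
\end{itemize}
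\end{thm}

Here is an outline of the proof. We cut $\varphi_n$ into wave packets. On these,
$\G$ contracts to a Heisenberg group, and \eqref{ann} forces $\M_\zeta$ to act
through the Weil representation. This gives (a), and Ratner's theorem applies.
The main problem is then to exclude the closed orbits, which is usually done
with Hecke operators. We show that the mass tending to such an orbit must lie at
distance $O(\sqrt{h_n})$ from it, in the directions moved by $\Sg_\zeta$. At that
scale the invariance makes certain Weyl operators commute. This is the isotropy
in (b).

The combination of microlocal analysis on $\g^*$ with Ratner's theorem is due to
Nelson and Venkatesh \cite{NV}, who work with a fixed tempered representation
and regular nilpotent centralizers. For Maass forms, lifts invariant under a
split torus were constructed in \cite{SV} and, for singular parameters, in
\cite{Si}. The separation of the two scales in section \ref{uncertainty} is
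borrowed from the theory of two-microlocal measures \cite{FK,AM}, and the passage
to a linear representation from Dani and Margulis \cite{DM}. To our knowledge,
Lemma \ref{weil}, Proposition \ref{isotropy} and the three theorems are new.

The method needs $\Sg_\zeta\ne\{1\}$. Hence it says nothing about the tempered
Maass forms, which make up most of the spectrum, or about the forms studied in
\cite{Ma,JLS,SS,FS}. Also, for noncompact $\X$ it does not exclude an escape of
mass.

\section{\bf The annihilator of a generalized Verma module.}

We view the symmetric algebra of $\g_\C$ as the algebra of polynomials on
$\g_\C$. For $h\in\C$ let $\Op_h$ be the $\G_\C$-equivariant linear map from it
to $\U$ such that $\Op_h(Y^k)=(-ihY)^k$. The orbit
$\mathcal O=\G_\C\xi$ is a smooth closed subvariety, isomorphic to
$\G_\C/\Lg_\C$, where $\Lg_\C$ is the connected subgroup with Lie algebra $\fl$.

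\begin{lem}\label{ideal}
Let $p$ be a polynomial vanishing on $\mathcal O$. There are polynomials
$p_{h,\eta}$ of bounded degree, depending holomorphically on
$(h,\eta)\in\C\times\z$ near $(0,\xi)$, such that $p_{0,\xi}=p$, $p_{0,\eta}$
vanishes on $\G_\C\eta$, and $\Op_h(p_{h,\eta})$ annihilates $\Mm(i\eta/h)$ for
$h\ne0$.
\end{lem}

\begin{proof}
Write $\Mm(\chi)=\C v\oplus\fu^-\Mm(\chi)$, where $v=1\otimes1$ and $\fu^-$ is
opposite to $\fu$. For $u\in\U$ let $\epsilon_\chi(u)$ be the coefficient of $v$
in $uv$. This functional is $\Lg_\C$-invariant. Hence
\[
(\Sigma_{h,\eta}f)(g)=\epsilon_{i\eta/h}(\Op_h(g^{-1}f))\qquad(g\in\G_\C)
\]
defines an equivariant map from the polynomials $f$ to $\C[\G_\C/\Lg_\C]$. By
the Poincar\'e--Birkhoff--Witt theorem, $\Sigma_{h,\eta}f$ is a polynomial in
$(h,\eta)$ and $(\Sigma_{0,\eta}f)(g)=f(g\eta)$. In particular $\Sigma_{0,\xi}$
is onto.

Let $E\subseteq\C[\G_\C/\Lg_\C]$ be the sum of the isotypic components of the
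types occurring in the $\G_\C$-module generated by $p$. It is finite
dimensional. Choose a finite dimensional module $F\ni p$ of polynomials,
containing only these types, with $\Sigma_{0,\xi}F=E$. Then
$\Sigma_{h,\eta}:F\to E$ is onto for $(h,\eta)$ near $(0,\xi)$, so the kernels
form a holomorphic vector bundle. Let $p_{h,\eta}$ be a local section through
$p$. The first two properties are clear.

Let $h\ne0$, $\Mm=\Mm(i\eta/h)$, and let $N\subseteq\U$ be the $\G_\C$-module
generated by $\Op_h(p_{h,\eta})$. Then $Nv$ is a $\q$-stable subspace of
$\fu^-\Mm$. Therefore $N\Mm=\U Nv=\U(\fu^-)Nv$ is a proper submodule, and is
zero if $\Mm$ is irreducible. Now $\Mm(\chi)$ is irreducible when
\begin{equation}\label{irreducible}
\langle\chi+\rho_\C,\alpha^\vee\rangle\notin\{1,2,\dots\}
\qquad\text{for all roots $\alpha$ of $\fu$},
\end{equation}
where $\rho_\C$ is the half sum of the roots of a Borel subalgebra of $\q$,
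\cite[Theorem 9.12]{Hu}. This holds for a dense set of $\chi$. The action of
$\U$ on $\Mm(\chi)\cong\U(\fu^-)$ is polynomial in $\chi$, so the last property
follows by continuity.
\end{proof}

Let $\varphi_n$ be attached to $\xi$. From now on we write $h$ for $h_n$. Since
$-ih\chi_n=\xi_n+O(h)$, the polynomials $p_n=p_{h,-ih\chi_n}$ satisfy
\begin{equation}\label{pn}
\Op_h(p_n)\in I_n,\qquad p_n=p_{0,\xi_n}+O(h),\qquad p_{0,\xi_n}\to p.
\end{equation}

\section{\bf A decomposition into coherent sequences.}

For $\zeta,Y\in\g$ consider the skew-symmetric operator
\[
a_\zeta(Y)=\sqrt h\,R(Y)-i\zeta(Y)/\sqrt h.
\]
Let $\zeta_n\in\g$ be a bounded sequence. We call a sequence of smooth vectors
$v_n$ \emph{coherent at $\zeta_n$} if $R(I_n)v_n=0$ and
\[
\|a_{\zeta_n}(Y_1)\cdots a_{\zeta_n}(Y_k)v_n\|=O(1)
\qquad(k\geq0,\ Y_1,\dots,Y_k\in\g).
\]
This is not affected by changing $\zeta_n$ by $O(\sqrt h)$. If $g_n\in\G$ is
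bounded, then $R(g_n)v_n$ is coherent at $\Ad(g_n)\zeta_n$, because $I_n$ is
$\G$-invariant. We say that $(\zeta,\nu)$ is a \emph{coherent limit} if, along a
subsequence, there are unit vectors $v_n$ coherent at $\zeta_n\to\zeta$ with
$|v_n|^2dx\to\nu$.

\begin{lem}\label{packets}
Every limit of $|\varphi_n|^2dx$ equals $\int\nu\,d\Prob(\zeta,\nu)$ for a
probability measure $\Prob$ carried by the coherent limits. If $Y\in\g$,
$c\in\R$ and $\|(hR(Y)-ic)\varphi_n\|\to0$, then $\zeta(Y)=c$ almost everywhere.
\end{lem}

\begin{proof}
We use a windowed Fourier transform. Give $\g$ the Lebesgue measure defined by
$B$, fix $\psi\in C_c^\infty(\g)$ with $\int|\psi|^2=1$ and set
\begin{gather*}
u(Z)=\psi(Z)R(\exp\sqrt hZ)\varphi_n,\\
\varphi_n^\zeta=(2\pi\sqrt h)^{-\dim\g/2}
\int_\g e^{-i\zeta(Z)/\sqrt h}u(Z)\,dZ.
\end{gather*}
These are smooth vectors annihilated by $I_n$. By the Plancherel formula,
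$\int\|\varphi_n^\zeta\|^2d\zeta=1$ and
\begin{equation}\label{barycenter}
\int\langle f\varphi_n^\zeta,\varphi_n^\zeta\rangle\,d\zeta
=\int\langle fu(Z),u(Z)\rangle\,dZ
=\langle f\varphi_n,\varphi_n\rangle+o(1)
\end{equation}
for $f\in C_c(\X)$.

The vector $a_\zeta(Y)\varphi_n^\zeta$ is the transform of
$(\sqrt hR(Y)-\partial_Y)u$. The formula for the derivative of the exponential
map shows that, with $A=\sqrt h\ad Z$,
\begin{gather*}
R(\exp\sqrt hZ)^{-1}(\sqrt hR(Y)-\partial_Y)R(\exp\sqrt hZ)
=hR(c_Y(Z))-\partial_Y,\\
c_Y(Z)=h^{-1/2}\Big(e^{-A}-\frac{1-e^{-A}}{A}\Big)Y.
\end{gather*}
The function $c_Y$ and its derivatives are bounded on the support of $\psi$,
uniformly in $n$. Apply a product of such operators to $\psi(Z)\varphi_n$ and use
\eqref{freq}. We obtain
\begin{equation}\label{moments}
\int\|a_\zeta(Y_1)\cdots a_\zeta(Y_k)\varphi_n^\zeta\|^2\,d\zeta=O(1).
\end{equation}
In the same way, by transforming $(\sqrt h\,\partial_Y-ic)u$,
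\begin{equation}\label{tight}
\Big(\int|\zeta(Y)-c|^2\|\varphi_n^\zeta\|^2\,d\zeta\Big)^{1/2}
=\|(hR(Y)-ic)\varphi_n\|+O(\sqrt h).
\end{equation}

Let $\Prob_n$ be the image of $\|\varphi_n^\zeta\|^2d\zeta$ under
$\zeta\mapsto(\zeta,\|\varphi_n^\zeta\|^{-2}|\varphi_n^\zeta|^2dx)$. The measures
of mass at most one on $\X$ form a compact metrizable space, so the $\Prob_n$ are
tight by \eqref{tight}. Pass to a subsequence along which $|\varphi_n|^2dx$ tends
to the given limit and $\Prob_n\to\Prob$. The integral formula follows from
\eqref{barycenter} and the last assertion from \eqref{tight}.

Let $\varepsilon>0$ and enumerate the words in a basis of $\g$. Apply Chebyshev's
inequality to \eqref{moments} for the $l$-th word, with an exceptional set of
measure $2^{-l}\varepsilon$. This gives sets $E_n$ with
$\Prob_n(E_n)\geq1-\varepsilon$, on which the unit vectors
$\varphi_n^\zeta/\|\varphi_n^\zeta\|$ satisfy all the coherence estimates with
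constants independent of $n$ and $\zeta$. Thus
$\bigcap_N\overline{\bigcup_{n\geq N}E_n}$ consists of coherent limits, and its
$\Prob$-measure is at least $1-\varepsilon$.
\end{proof}

It remains to prove Theorem \ref{main} for one coherent limit $(\zeta,\nu)$. We
fix it, together with the $v_n$ and $\zeta_n$, and write $a=a_{\zeta_n}$. Since
$-ihR(Y)-\zeta_n(Y)=-i\sqrt h\,a(Y)$, we have for any polynomial $f$
\begin{equation}\label{taylor}
R(\Op_h(f))=\sum_{k\geq0}h^{k/2}f^{(k)}(-ia).
\end{equation}
Here $f^{(k)}$ is the term of degree $k$ in the Taylor expansion of $f$ at
$\zeta_n$, evaluated on the operators $-ia(Y)$ in the symmetric order. (It
suffices to check this for the powers of $Y-\zeta_n(Y)$.)

\begin{lem}\label{center}
The point $\zeta$ lies in $\mathcal O$. Moreover we may assume that $\zeta_n$
lies in $\G_\C\xi_n$ and has centralizer $\m_\zeta$.
\end{lem}

\begin{proof}
Let $p$ vanish on $\mathcal O$. Applying \eqref{pn} and \eqref{taylor} to $v_n$
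we see that
\begin{equation}\label{near}
p_{0,\xi_n}(\zeta_n)=O(\sqrt h).
\end{equation}
Hence $p(\zeta)=0$. Thus $\zeta=g\xi$ for some $g\in\G_\C$.

Let $\m=\m_\zeta$. The adjoint action $\G\times\m\to\g$ is a submersion at
$(1,\zeta)$. After translating $v_n$ by elements tending to $1$, which does not
change $\nu$, we may assume that $\zeta_n\in\m$. Choose polynomials
$p^1,p^2,\dots$ vanishing on $\mathcal O$ whose differentials at $\zeta$ form a
basis of the conormal space $\m_\C$. The maps
$(p^l_{0,\xi_n})_l:\m_\C\to\C^{\dim\m}$ converge to a map with an invertible
derivative at $\zeta$. So, for large $n$, they are uniformly bi-Lipschitz on a
fixed neighborhood of $\zeta$. They vanish at $g\xi_n$ and at its complex
conjugate, which also belongs to $\G_\C\xi_n$ because $\xi_n$ is real. Both
points lie in $\m_\C$ and tend to $\zeta$. Hence $g\xi_n$ is real, and
$\zeta_n-g\xi_n=O(\sqrt h)$ by \eqref{near}. Replace $\zeta_n$ by $g\xi_n$. For
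large $n$ its centralizer is $\m$.
\end{proof}

\section{\bf The centralizer acts through the Weil representation.}

We drop the subscript $\zeta$ from $\M$, $\Sg$ and $\fv$. Fix a free ultrafilter
on the set of the indices $n$. Let $\D$ be the space of all sequences coherent at
$\zeta_n$, with the form $\langle u,u'\rangle=\lim\langle u_n,u_n'\rangle$, the
limit being taken along the ultrafilter. Let $\Hh$ be the Hilbert space obtained
by dividing by the null vectors and completing. The operators $a(Y)$ preserve
$\D$. Being skew-symmetric, they preserve the null vectors too. The operators
$R(g)$, $g\in\M$, and
\[
W(Y)=R(\exp\sqrt hY)\qquad(Y\in\fv)
\]
preserve $\D$ and define unitary operators on $\Hh$. Clearly
$R(g)W(Y)R(g)^{-1}=W(\Ad(g)Y)$.

For $Y\in\fv$ we have $\zeta_n(Y)=0$. Taylor's formula, with the remainder
bounded in terms of $a(Y)^2u$, shows that $t\mapsto W(tY)u$ has derivative
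$a(Y)u$ at zero for $u\in\D$. Furthermore
\[
\exp(\sqrt hY)\exp(\sqrt hY')=\exp(\sqrt h(Y+Y'))\exp(hZ_n),
\qquad Z_n\to\tfrac12[Y,Y'],
\]
and $\|R(\exp hZ_n)u_n-e^{i\zeta_n(Z_n)}u_n\|\leq\sqrt h\|a(Z_n)u_n\|\to0$.
Hence
\begin{equation}\label{weyl}
W(Y)W(Y')=e^{i\sigma(Y,Y')/2}W(Y+Y').
\end{equation}
Thus $W$ is a continuous unitary representation of the Heisenberg group of
$(\fv,\sigma)$.

\begin{lem}\label{weil}
A bounded operator on $\Hh$ which commutes with $W(\fv)$ commutes with $R(\M)$.
\end{lem}

\begin{proof}
Let $Z\in\m$ and let the $p^l$ be as in the proof of Lemma \ref{center}. Since
$p^l_{0,\xi_n}$ vanishes on $\G_\C\zeta_n$, its differential at $\zeta_n$ lies in
$\m_\C$. These differentials converge to a basis. By \eqref{pn} there is a linear
combination $f_n$ of the $p_n^l$, with bounded coefficients, such that
\[
\Op_h(f_n)\in I_n,\qquad f_n(\zeta_n)=O(h),\qquad df_n(\zeta_n)=Z+O(h).
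\]
Insert $f_n$ in \eqref{taylor} and divide by $h$. It follows that on $\D$ the
operator
\[
b(Z)=a(Z)/\sqrt h=R(Z)-i\zeta_n(Z)/h
\]
is a noncommutative polynomial in the $a(Y)$, $Y\in\g$, of bounded degree and
with bounded coefficients. So $b(Z)$ preserves $\D$, and $a(Z)=\sqrt h\,b(Z)$
maps $\D$ to the null vectors. This holds for all $Z\in\m$. Therefore, modulo the
null vectors, $b(Z)$ is a polynomial in the $a(Y)$ with $Y\in\fv$.

Let $T$ commute with $W(\fv)$. Then
$\langle Ta(Y)u,u'\rangle=-\langle Tu,a(Y)u'\rangle$ for $Y\in\fv$ and
$u,u'\in\D$. Thus any polynomial in these operators may be moved across $T$,
turning into its formal adjoint. Since $b(Z)$ is skew-symmetric,
$\langle Tb(Z)u,u'\rangle=-\langle Tu,b(Z)u'\rangle$. The group
$U_t=e^{-it\zeta_n(Z)/h}R(\exp tZ)$ preserves $\D$ and has derivative $b(Z)$
there, again by Taylor's formula. Hence $\langle TU_tu,U_tu'\rangle$ is constant
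in $t$. On $\Hh$ the operator $R(\exp tZ)$ is a scalar multiple of $U_t$, so it
commutes with $T$.
\end{proof}

A uniformly bounded sequence of functions $f_n$ on $\X$ defines an operator
$\Phi(f_n)$ on $\Hh$ by
$\langle\Phi(f_n)u,u'\rangle=\lim\langle f_nu_n,u'_n\rangle$. The map $\Phi$ is
positive, $\|\Phi(f_n)\|\leq\limsup\|f_n\|_\infty$, and
\begin{equation}\label{covariance}
\begin{aligned}
W(Y)\Phi(f_n)W(Y)^{-1}&=\Phi(f_n(\,\cdot\,\exp\sqrt hY))&&(Y\in\fv),\\
R(g)\Phi(f_n)R(g)^{-1}&=\Phi(f_n(\,\cdot\,g))&&(g\in\M).
\end{aligned}
\end{equation}
For a fixed $f\in C_c(\X)$ the operator $\Phi(f)$ commutes with $W(\fv)$, hence
with $R(\M)$. Since $\nu(f)=\langle\Phi(f)v,v\rangle$, where $v=(v_n)$, this
proves Theorem \ref{main}(a).

By the Stone--von Neumann theorem, $\Hh$ is the tensor product of the irreducible
representation and a multiplicity space. The Schmidt decomposition of $v$ gives
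countably many irreducible subspaces $\Hh_l$ such that $\nu$ is a convex
combination of measures $\nu_l$, where $\nu_l(f)$ is the scalar to which
$\Phi(f)$ compresses on $\Hh_l$. Each $\Hh_l$ is $R(\M)$-stable by Lemma
\ref{weil}. It suffices to prove (b) and (c) for each $\nu_l$. So we replace
$\Hh$ by $\Hh_l$, $\Phi$ by its compression and $\nu$ by $\nu_l$. Now $\Hh$ is
irreducible under $W(\fv)$, hence separable, \eqref{covariance} still holds, and
$\Phi(f)=\nu(f)$ for $f\in C_c(\X)$.

\section{\bf An uncertainty principle near a closed orbit.}\label{uncertainty}

Let $\V$ be a finite dimensional real representation of $\G$, with a euclidean
norm, and let $\Lambda\subseteq\V$ be a closed discrete $\Gamma$-invariant set.
Write $\V=\V_0\oplus\V_1$ and $w=w_0+w_1$, where $\V_0$ is the space of
$\Sg$-fixed vectors and $\V_1$ is its $\Sg$-stable complement. The group $\G$
acts on $\X\times\V$ by $(x,w)g=(xg,g^{-1}w)$. The formula
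\[
\widehat F(\Gamma g)=\sum_{w\in g^{-1}\Lambda}F(\Gamma g,w)
\]
defines a positive equivariant map $C_c(\X\times\V)\to C_c(\X)$. The number of
nonzero terms is bounded in terms of the support of $F$. Let $m$ be the
restriction of the Radon measure $F\mapsto\nu(\widehat F)$ to
$\T=\X\times\V_0$.

The set $g^{-1}\Lambda\cap\V_0$ does not change if $g$ is multiplied on the right
by an element of $\Sg$. Consider the points $(\Gamma g,w)\in\T$ for which
$|w|\leq N$ and this set has at most $N'$ elements of norm at most $N$. They form
an $\Sg$-invariant set of measure at most $N'$. Thus
\begin{equation}\label{finitepieces}
\text{$\T$ is a countable union of $\Sg$-invariant sets of finite $m$-measure.}
\end{equation}

We magnify the directions $\V_1$. For $F\in C_c(\T\times\V_1)$ let
\[
\Psi(F)=\Phi(\widehat{F_n}),\qquad F_n(x,w)=F(x,w_0,w_1/\sqrt h).
\]
Then $\Psi$ is a positive operator valued Radon measure on $\T\times\V_1$. By
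\eqref{covariance} and uniform continuity, for $Y\in\fv$ and $s\in\Sg$,
\begin{align}
W(Y)\Psi(F)W(Y)^{-1}&=\Psi\big(F(x,w,y-(Yw)_1)\big),\label{covW}\\
R(s)\Psi(F)R(s)^{-1}&=\Psi\big(F(xs,w,s^{-1}y)\big).\label{covS}
\end{align}
These identities between measures extend to integrable Borel functions. The next
lemma says that the magnification loses no mass.

\begin{lem}\label{noloss}
For $b\in C_c(\T)$ we have $\Psi(b\otimes1)=m(b)$.
\end{lem}

\begin{proof}
Let $\mathbb S$ be the sphere of rays $[y]$ in $\V_1$. Let $\kappa$ be a smooth
non-increasing function of the norm on $\V_1$, equal to $1$ on the unit ball and
compactly supported. For $r\geq1$ and $0\leq b\in C_c(\T\times\mathbb S)$ put
\[
F_n^r(x,w)=b(x,w_0,[w_1])
\Big(\kappa(rw_1)-\kappa\Big(\frac{w_1}{r\sqrt h}\Big)\Big).
\]
For large $n$ this function is non-negative and vanishes for $|w_1|<r\sqrt h$.
The operators $\Phi(\widehat{F_n^r})$ decrease as $r$ grows, so they have a
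strong limit $\beta(b)$.

On a compact set, the translation by $\exp\sqrt hY$ moves $x$ and $w$ by
$O(\sqrt h)$. Hence it moves $[w_1]$ by $O(1/r)$ on the support of $F_n^r$, and it
changes the two cutoffs by $O(r\sqrt h)$ and $O(1/r)$. Let $n\to\infty$ and then
$r\to\infty$ in \eqref{covariance}. We see that $\beta(b)$ commutes with
$W(\fv)$. So it is a scalar, and $\beta$ is a Radon measure on
$\T\times\mathbb S$.

For $s\in\Sg$ there is $C\geq1$ with
$\kappa(Cy)\leq\kappa(s^{-1}y)\leq\kappa(y/C)$. So the translate of $F_n^r$ by
$s$ lies between the functions $F_n^{Cr}$ and $F_n^{r/C}$ formed with the
translate of $b$. By \eqref{covariance}, $\beta$ is $\Sg$-invariant. If $b$ does
not depend on the ray, the definitions give
\begin{equation}\label{split}
m(b)=\beta(b)+\Psi(b\otimes1).
\end{equation}

In particular the image of $\beta$ on $\T$ is at most $m$. For an invariant set
$E$ as in \eqref{finitepieces}, the restriction of $\beta$ to
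$E\times\mathbb S$ therefore projects to a finite $\Sg$-invariant measure on
$\mathbb S$. This measure is zero, by Furstenberg's argument. Indeed, if
$u_t\in\Sg$ is a unipotent one-parameter group, then $u_ty$ is a polynomial in
$t$, so $[u_ty]$ tends to the ray of a $u_t$-fixed vector. By Poincar\'e
recurrence, almost every ray is spanned by a $u_t$-fixed vector. Finitely many
such groups generate $\Sg$, which fixes no nonzero vector of $\V_1$. Hence
$\beta=0$, and the lemma follows from \eqref{split}.
\end{proof}

Extend each $\theta\in\V_1^*$ by zero on $\V_0$. For $w\in\V_0$ define
$\theta_w\in\fv$ by
\[
\sigma(\theta_w,Y)=\theta(Yw)\qquad(Y\in\fv).
\]
Then $(s\theta)_w=\Ad(s)\theta_w$ for $s\in\Sg$.

\begin{pro}\label{isotropy}
For $m$-almost all $(x,w)\in\T$ we have $\sigma(\theta_w,\theta'_w)=0$ for all
$\theta,\theta'\in\V_1^*$.
\end{pro}

\begin{proof}
By Lemma \ref{noloss} and the Radon--Nikodym theorem, for each $\theta$ there are
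contractions $U_{x,w}(\theta)$ of $\Hh$ such that
\[
\Psi(1_E\otimes e^{i\theta})=\int_EU_{x,w}(\theta)\,dm(x,w)
\qquad(m(E)<\infty),
\]
and $U_{x,w}(0)=1$. By \eqref{covW}, applied to a countable dense set of $Y$,
\[
W(Y)U_{x,w}(\theta)W(Y)^{-1}=e^{-i\theta(Yw)}U_{x,w}(\theta)
\qquad(Y\in\fv)
\]
almost everywhere. By \eqref{weyl}, $W(\theta_w)$ satisfies the same relation.
Since $\Hh$ is irreducible,
\[
U_{x,w}(\theta)=c_{x,w}(\theta)W(\theta_w),\qquad
c_{x,w}(\theta)\in\C,\quad|c_{x,w}(\theta)|\leq1.
\]

Call $\theta$ unstable if $s_l\theta\to0$ for some $s_l\in\Sg$. For such a
$\theta$ and an invariant set $E$ of finite measure, \eqref{covS} gives
\[
\int_Ec_{x,w}(\theta)W((s_l\theta)_w)\,dm=\Psi(1_E\otimes e^{is_l\theta}).
\]
Let $l\to\infty$. By dominated convergence and Lemma \ref{noloss},
$\int_Ec_{x,w}(\theta)\,dm=m(E)$. In view of \eqref{finitepieces}, this means that
\begin{equation}\label{unitary}
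U_{x,w}(\theta)=W(\theta_w)\quad\text{almost everywhere, if $\theta$ is unstable.}
\end{equation}

Let $\theta$ and $\theta'$ be unstable. Since $\Psi$ is a positive measure,
$U_{x,w}$ is an operator valued positive definite function on the countable group
$\mathbb Q\theta+\mathbb Q\theta'$, for almost all $(x,w)$. By Naimark's dilation
theorem, it is the compression to $\Hh$ of a unitary representation of this
commutative group on a larger space. A unitary operator whose compression to $\Hh$
is unitary preserves $\Hh$. So \eqref{unitary} implies that $W(t\theta_w)$
commutes with $W(\theta'_w)$ for all $t\in\mathbb Q$. By \eqref{weyl},
$\sigma(\theta_w,\theta'_w)=0$.

It remains to see that the unstable elements span $\V_1^*$. Their span is
$\Sg$-stable and contains every eigenvector, with a nonzero eigenvalue, of a
hyperbolic element of $\s$. The hyperbolic elements generate $\s$, so $\s$ acts
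trivially on the quotient. Hence the quotient is zero.
\end{proof}

\section{\bf The equality $\nu=c\,dx$.}\label{equality}

In this section we prove Theorems \ref{main} and \ref{maass}. The group $\Sg$ is
generated by $\Ad$-unipotent one-parameter subgroups. We use the following
results of Ratner \cite{Ra} and of Dani and Margulis \cite{DM}; see also
\cite[sections 2 and 3]{MS}. Every $\Sg$-invariant ergodic probability measure on
$\X$ is the $\Hg$-invariant measure on a closed orbit $\Gamma g\Hg$, where
$\Hg\supseteq\Sg$ is closed and connected. The groups $g\Hg g^{-1}$ obtained in
this way form a countable family. For each of them, the $\Gamma$-orbit of a
nonzero vector of $\bigwedge^{\dim\h}\Ad(g)\h$ is closed and discrete in
$\V=\bigwedge\g$.

Thus $\Hg_x$ is defined for almost all $x$. Let
$w(x)\in\bigwedge^{\dim\h_x}\h_x$ be the vector, unique up to sign, to which the
invariant probability measure on $x\Hg_x$ assigns volume one. It is fixed by
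$\Hg_x$, because this group contains a lattice and so is unimodular. In
particular $w(x)\in\V_0$. Also, $w(\Gamma g)\in g^{-1}\Lambda$ for one of
countably many closed discrete $\Gamma$-invariant sets $\Lambda$. Hence, by the
definition of $m$, the conclusion of Proposition \ref{isotropy} holds at $w=w(x)$
for $\nu$-almost all $x$.

Fix such an $x$ and let $\h=\h_x$, $\fr=[\s,\h^\perp]$. The stabilizer $\g_w$
contains and normalizes $\h$. So $\s$ acts trivially on $\g_w/\h$, hence on
$\h^\perp/\g_w^\perp$, and $\fr=[\s,\g_w^\perp]$. For $\theta\in\V^*$ define
$r_\theta\in\g$ by $B(r_\theta,Y)=\theta(Yw)$, $Y\in\g$. The map
$\theta\mapsto r_\theta$ is $\Sg$-equivariant with image $\g_w^\perp$. Therefore
it maps $\V_1^*$ onto $\fr$. For $\theta,\theta'\in\V_1^*$ we have
$[\zeta,\theta_w]=r_\theta$, so that
\[
\sigma^*(r_\theta,r_{\theta'})=\sigma(\theta_w,\theta'_w)=0.
\]
This proves Theorem \ref{main}(b).

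\begin{lem}\label{full}
If $\s\ne0$ and $\fr=0$, then $\Hg_x=\G$.
\end{lem}

\begin{proof}
The equality $\fr=0$ means that $[\s,\g]\subseteq\h$. The subalgebra generated by
$[\s,\g]$ is normalized by $[\s,\g]$ and by the centralizer of $\s$, which
together span $\g$. So $\h$ contains a nonzero ideal of $\g$. Since $\Gamma$ is
irreducible, the closed orbit $x\Hg_x$ is dense.
\end{proof}

Suppose now that $\ad\xi$ has real eigenvalues and $\Sg_\xi\ne\{1\}$. Then $\zeta$
and $\xi$ are $\G$-conjugate to the same point of the closed positive chamber in
$\fa$, so $\s\ne0$. Choose a Cartan decomposition $\g=\fk+\p$, with involution
$\vartheta$, such that $\zeta\in\p$. Then $\m\cap\p\subseteq\s+\fa_\zeta$, where
$\fa_\zeta$ is the intersection of the center of $\m$ with $\p$. Give $\V$ the
scalar product for which the adjoint of $Y\in\g$ is $Y^*=-\vartheta Y$.

An element $g\in\exp\fa_\zeta$ preserves $\nu$ and commutes with $\Sg$. Hence it
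permutes the ergodic components, and $w(xg)=\pm g^{-1}w(x)$ almost everywhere. It
acts on $\V$ as a positive self-adjoint operator, so every recurrent point of
$\V/\pm$ is fixed. By Poincar\'e recurrence, $\fa_\zeta w(x)=0$ for almost all $x$.

For such a vector $w=w(x)$ we claim that $\langle Yw,w\rangle=0$ for all $Y\in\g$.
This is clear for $Y\in\fk$ and for $Y\in\m\cap\p$. It holds for $Y\in[\zeta,\g]$
because $\zeta$ is self-adjoint and $\zeta w=0$. These spaces span $\g$. Therefore
\[
\|Y^*w\|^2-\|Yw\|^2=\langle[Y,Y^*]w,w\rangle=0,
\]
so $\g_w$ is $\vartheta$-stable. Then $\fr=[\s,\g_w^\perp]$ is $\vartheta$-stable,
and $B$ is nondegenerate on it. Since $\zeta\in\g_w$ commutes with $\s$, we also
have $[\zeta,\fr]=\fr$. Hence $\sigma^*$ is nondegenerate on $\fr$. By (b),
$\fr=0$, and Lemma \ref{full} completes the proof of Theorem \ref{main}.

In order to apply it we need one remark. Let $\Omega$ and $\Omega_\K$ be the
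Casimir elements of $\g$ and $\fk$ defined by $B$. For a suitable basis $Y_l$ of
$\g$,
\[
\sum_l\|R(Y_l)u\|^2=\langle R(2\Omega_\K-\Omega)u,u\rangle.
\]
Each $R(Y_l)$ changes the highest weight of a $\K$-type by a bounded amount. By
induction, \eqref{freq} holds whenever $\varphi_n$ is an eigenvector of $\Omega$
with eigenvalue $O(h^{-2})$ and its $\K$-types have highest weights of length
$O(h^{-1})$.

\begin{proof}[Proof of Theorem \ref{maass}]
Let $h_n=1/|\lambda_n|$ and $\xi_n=h_n\lambda_n$. We may assume that
$\xi_n\to\xi$. By \eqref{regular} the centralizer of $\xi$ is the Lie algebra of
$\Lg$. Since $\Pg$ is not minimal, $\Sg_\xi\ne\{1\}$. The function
$\langle R(g)\varphi_n,\varphi_n\rangle$ is the spherical function with parameter
$\rho_\Lg+i\lambda_n$. Hence $\varphi_n$ generates the spherical constituent of
the representation unitarily induced from the character $e^{i\lambda_n}$ of
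$\Pg$. In particular it is a smooth vector, and \eqref{freq} holds.

Let $\chi_n=i\lambda_n+\rho-\rho_\Lg$ and let $\q$ be opposite to the complexified
Lie algebra $\q^+$ of $\Pg$. Evaluation at $1\in\G$ is a functional on the smooth
induced representation which generates a quotient of
$\U\otimes_{\U(\q^+)}\C_{-\chi_n}$. The translates of this functional separate
vectors, so the transpose of the annihilator of that module kills the induced
representation. The module is irreducible by \eqref{irreducible}, because the
relevant numbers are not real. Hence its restricted dual is $\Mm(\chi_n)$, and
\eqref{ann} holds. Thus $\varphi_n$ is attached to $\xi$ and Theorem
\ref{main}(c) applies.
\end{proof}

Here is an example, in the spirit of \cite{RS}. Let $\G=\mathrm{SO}^0_{p,q}$, with
$p,q\geq2$ and $p+q\geq5$, and let $\Pg$ be the stabilizer of an isotropic line
$\R e$. Let $\Gamma$ be a cocompact lattice meeting $\Hg=\mathrm{SO}^0_{p-1,q}$ in
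a lattice; the standard lattices defined by quadratic forms have this property.
The period over $(\Gamma\cap\Hg)\backslash\Hg$ is a singular measure on $\Y$, so
it is nonzero on Maass forms with arbitrarily large Laplace eigenvalue. The
periods of the translates of such a form give a $\K$-invariant eigenfunction on
the hyperboloid $\G/\Hg$. It solves a radial differential equation, whose smooth
solution is unique up to a scalar. For a large eigenvalue that solution is the
analytic continuation of $y\mapsto\int_\K|(y,ke)|^s\,dk$ to a point
$s=1-\frac{p+q}2+it$ with $t$ real and large. Hence all these forms, except for
finitely many, are as in Theorem \ref{maass}.

\section{\bf The limits of harmonic forms.}

In this section we prove Theorem \ref{harmonic}. Let $\g=\fk+\p$ be the Cartan
decomposition defined by $\K$. By Kuga's lemma, a harmonic $j$-form with
coefficients in $E_k$ is a $\K$-map $\bigwedge^j\p\otimes E_k^*\to C^\infty(\X)$
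on whose image $\Omega$ acts by the same scalar as on $E_k$,
\cite[chapter II]{BW}. The unitary representations that contribute are the modules
$A_\q(\lambda)$ of Vogan and Zuckerman \cite{VZ}, where $\lambda$ is a character
of $\fl$, equal to the $\q$-highest weight of $E_k^*$, and
$\dim(\fu\cap\p_\C)\leq j$. (For our groups they are listed in
\cite[chapter VI]{BW}.) In both (a) and (b) there is exactly one such module.
Passing to a subsequence in (a), we may write $\lambda=ik\xi$ with a fixed
$\xi\in\fk$. We may take $\fl$ to be the centralizer of $\xi$, and then
$\dim(\fu\cap\p_\C)=j$ and
\[
\s_\xi\cong\mathfrak{su}_{d-1,1}\ \text{ in (a)},\qquad
\s_\xi\cong\mathfrak{so}_{d-2j,1}\ \text{ in (b)}.
\]
The $\K$-map $\bigwedge^j\p\otimes E_k^*\to A_\q(\lambda)$ is unique up to a
scalar, and its image is the $\K$-type with highest weight
$\lambda+2\rho(\fu\cap\p_\C)$.

Let $\varphi_k$ be a unit vector in the image of $\omega_k$. By the Schur
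orthogonality relations, $|\varphi_k|^2dx$ projects to $|\omega_k|^2\vol_\Y$. The
module $A_\q(\lambda)$ is obtained by applying a derived Zuckerman functor to the
generalized Verma module induced from the character $\lambda+2\rho(\fu)$ of the
opposite parabolic subalgebra. These functors do not decrease annihilators,
\cite[section 6.3]{Wa}. Hence $\varphi_k$ is attached to $\xi$, with $h=1/k$.

The eigenvalues of $\Omega_\K$ and $\Omega$ on $\varphi_k$ are both
$|\lambda|^2+O(k)$. Their difference is the sum of the $\|R(Y)\varphi_k\|^2$ over
an orthonormal basis of $\p$. So $\|hR(Y)\varphi_k\|\to0$ for $Y\in\p$. Also,
$\|(hR(Z)-i\xi(Z))\varphi_k\|\to0$ for $Z$ in the center of $\fk$. By Lemma
\ref{packets} we need only consider the pairs $(\zeta,\nu)$ for which
$\zeta\in\fk$ and $\zeta$ agrees with $\xi$ on the center of $\fk$.

Consider (a). As a matrix, $\zeta$ has the same eigenvalues as $\xi$, with
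multiplicities $1$ and $d$, and it has the same eigenvalue on the $\K$-stable
negative line. Hence $\s_\zeta\cong\mathfrak{su}_{d-1,1}$, the space $\fv_\zeta$ is
its standard module $\C^d$, and $\sigma^*$ is a nonzero multiple of the imaginary
part of the hermitian form. Suppose $y$ lies in a real isotropic submodule. For
$Z\in\s_\zeta$ the number $(Zy,y)$ is purely imaginary, so it is zero. By complex
linearity it is zero for all $Z\in\mathfrak{sl}_d(\C)$. Thus the operator
$(\,\cdot\,,y)y$ is a scalar, and $y=0$ because $d\geq2$. So
$[\s_\zeta,\h_x^\perp]=0$ by Theorem \ref{main}(b), and Lemma \ref{full} shows
that $\nu=dx$.

Consider (b). Identify $\g$ with $\bigwedge^2\R^{d,1}$. The kernel $U$ of $\zeta$
has signature $(d-2j,1)$ and contains the $\K$-fixed vector. We have
$\s_\zeta=\mathfrak{so}(U)$ and
\[
\g=\mathfrak{so}(U)\oplus(U^\perp\wedge U)\oplus\mathfrak{so}(U^\perp).
\]
Since $\dim U\geq3$, the $\s_\zeta$-module $U$ is absolutely irreducible. Hence
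$\h_x$ is the sum of $\s_\zeta$, of $F'\wedge U$ for a subspace
$F'\subseteq U^\perp$, and of a subspace of $\mathfrak{so}(U^\perp)$. Let $F$ be
the orthogonal complement of $F'$ in $U^\perp$. As $\h_x$ is a subalgebra,
\[
\mathfrak{so}(F^\perp)\subseteq\h_x
\subseteq\mathfrak{so}(F^\perp)\oplus\mathfrak{so}(F),
\qquad[\s_\zeta,\h_x^\perp]=F\wedge U.
\]
Now $(\ad\zeta)^{-1}(f\wedge u)=\zeta^{-1}f\wedge u$. By Theorem \ref{main}(b),
$F$ is isotropic for the symplectic form $(f,\zeta^{-1}f')$ on the
$2j$-dimensional space $U^\perp$. Therefore $\dim F\leq j$. The $\Hg_x$-orbit of
the base point of $\G/\K$ is the hyperbolic subspace defined by $F^\perp$. So the
invariant measure on the compact orbit $x\Hg_x$ projects to the normalized volume
of a closed immersed totally geodesic submanifold of codimension $\dim F$. There
are only countably many of these, and (b) follows.

For (c) we use a Poincar\'e series. Let $\N$ be the hypersurface and let
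$y^0\in\R^{d,1}$ be a unit normal vector to one of its lifts. Since $\N$ and $\Y$
are compact, $\Gamma y^0$ is closed and discrete, and the number of its points in
a euclidean ball grows polynomially with the radius. For large even $k$ put
\[
\psi_k(y)=\frac{(y_1+iy_2)^k}{(y_1^2+\dots+y_d^2)^{k-1+d/2}},\qquad
\phi_k(\Gamma g)=\sum_{y\in\Gamma y^0}\psi_k(g^{-1}y).
\]
The function $\psi_k$ is the Kelvin transform of a harmonic polynomial on $\R^d$.
So it is a solution of the wave equation, homogeneous of degree $2-k-d$. Hence it
has the same Casimir eigenvalue as $E_{k-1}$, the space of the polynomial
solutions homogeneous of degree $k-1$. Its $\K$-type occurs in
$\p\otimes E_{k-1}^*$. By Kuga's lemma, $\phi_k$ defines a harmonic one-form with
coefficients in $E_{k-1}$.

On the hyperboloid $(y,y)=1$, the function $\psi_k$ has modulus one on the unit
circle $C$ of the $(y_1,y_2)$-plane and is exponentially small away from $C$. So
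$\phi_k$ is exponentially small outside any neighborhood of the compact set
$\{\Gamma g:\ g^{-1}\Gamma y^0\cap C\ne\emptyset\}$, which projects into $\N$.
Choose $g$ so that $gC$ contains $y^0$ and no point of $\Gamma y^0$ other than
$\pm y^0$. Then $|\phi_k(\Gamma g)|\geq\frac12$ for large even $k$. The first
derivatives of $\phi_k$ are $O(k)$, so $\|\phi_k\|$ is bounded below by a negative
power of $k$. Therefore every limit of the normalized masses is supported on $\N$.
By (b) it is the normalized volume of $\N$.

\end{document}
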